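\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bC}{\mathbf C}
\newcommand{\bK}{\mathbf K}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{On the approximation of formal Lie groups by algebraic groups}
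\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study formal Lie groups and their buds over an algebraically closed field of characteristic $p$, in any number of parameters and without commutativity. For odd $p$ we describe all formal Lie groups up to isogeny in terms of algebraic groups and commutative data. We deduce that a formal Lie group agrees to arbitrarily high order with algebraic groups exactly when its center satisfies Manin's symmetry condition, that the tower of moduli stacks of buds is Mittag-Leffler on geometric points, and that one can decide whether a restricted Lie algebra comes from an affine algebraic group. For $p=2$ the approximation theorem is false, and it is undecidable whether a bud comes from an algebraic group.
\end{abstract}
\maketitle

\section*{Introduction}

The purpose of this paper is to determine which formal Lie groups in positive characteristic are limits of algebraic groups.

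A formal Lie group is assembled from its truncations, Lazard's \emph{buds}. Smithling \cite{Sm} made this the organizing principle of the moduli theory in the commutative, $1$-parameter case: the moduli stack is the limit of the algebraic stacks of $n$-buds, which are smooth and are stratified by height. That tower is controlled by Lazard's theorem that every commutative bud extends \cite{La1}. The theorem persists in any number of parameters \cite{La2}, and Kothari and Mundinger \cite{KM} have proved its analog for Frobenius kernels.

Without commutativity, buds need not extend, and two questions arise. Which buds come from formal Lie groups, and which come from algebraic groups? In characteristic $0$ they are answered by Lie's third theorem and by Chevalley's theory of algebraic Lie algebras. In characteristic $p$ the Lie algebra no longer governs the group, and a priori each question involves infinitely many conditions.

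The earlier work closest to ours is that of Dieudonn\'e and Manin. Dieudonn\'e \cite{Di1,Di2} showed that a formal Lie group is linear modulo its center, and that the commutator subgroup of a linear one is algebraic. This leaves the central extensions, and these can be far from algebraic: the formula
\[
 (x,y,z)(x',y',z')=\Bigl(x+x',\ y+y',\ z+z'+\sum\nolimits_{i,j\geq 0}a_{ij}x^{p^i}y'^{p^j}\Bigr)
\]
is a group law for every infinite matrix $(a_{ij})$. For commutative groups, Manin \cite{Ma} found an obstruction to algebraicity, the symmetry of the Newton polygon. His conjecture that there is no other was proved by Honda and Serre; see \cite{Ta}. We shall see that for odd $p$ there is no other obstruction for \emph{any} formal Lie group, provided one asks for algebraicity to arbitrary finite order.

We now describe the contents of the paper. We work over an algebraically closed field $k$ of characteristic $p$. We write $G[r]$ for the $r$th Frobenius kernel of $G$, and $X(G)$ for the largest $p$-divisible subgroup of its center having no multiplicative part. We call $G$ a \emph{limit of algebraic groups} if for every $r$ there is a smooth algebraic group $P$ with $P[r]\simeq G[r]$.

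Section \ref{s:red} reduces the study of $G$ to that of central extensions of linear formal groups by Witt vectors. In \S\ref{s:ext} we analyze such extensions. The main point is that the Jacobi identity forces everything not coming from the abelianization to be finitely generated over Frobenius (\ref{fg}), and consequently algebraic (\ref{key}). In \S\ref{s:odd} we draw the conclusions.

\begin{thm*}[\ref{structure}]
Let $p$ be odd. Every formal Lie group $G$ is isogenous to the product of $X(G)$ and a group obtained from an affine algebraic group by three operations: pullback along a formal homomorphism to a commutative quotient, pushout along a formal homomorphism from a central subgroup, and twisting by a $2$-cocycle on a commutative quotient.
\end{thm*}

\begin{thm*}[\ref{manin}]
Let $p$ be odd. A formal Lie group $G$ is a limit of algebraic groups if and only if the Newton polygon of $X(G)$ is symmetric. It is a limit of affine algebraic groups if and only if $X(G)=0$.
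\end{thm*}

In one parameter this singles out the heights $1$, $2$ and $\infty$. In general it yields the following substitute for Lazard's extension theorem.

\begin{thm*}[\ref{ML}, \ref{lie}]
Let $p$ be odd. For all $d$ and $n$ there is a computable $N$ such that every $d$-parameter $n$-bud over $k$ which extends to an $N$-bud extends to a formal Lie group. The $n$-buds of formal Lie groups, and those of affine algebraic groups, form computable constructible sets. In particular, there is an algorithm which decides whether a restricted Lie algebra over $\ol\FF_p$ is the Lie algebra of a smooth affine algebraic group.
\end{thm*}

The hypothesis on $p$ enters only in a calculation with commutative groups (\ref{inj}). In \S\ref{s:two} we show that it cannot be removed.

\begin{thm*}[\ref{two}]
Let $p=2$. There is a solvable formal Lie group $G$ with $X(G)=0$ which is not a limit of algebraic groups. No algorithm decides whether an infinitesimal group scheme over $\ol\FF_2$ is a Frobenius kernel of a smooth algebraic group.
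\end{thm*}

For $p=2$ we leave open the Mittag-Leffler property, and the decision problem for Lie algebras alone.

\subsection*{Notation and conventions}
An \emph{algebraic group} is a smooth connected group scheme of finite type over $k$, and $\wh H$ is the completion of $H$ at the identity. Subgroups are closed. We write $W_n$ for the Witt vectors of length $n$, with Frobenius $F$ and shift $V$. A \emph{Witt product} is a finite product of groups $W_j$. Matrices over the twisted rings $k[F]$ and $k[[F]]$ are identified with homomorphisms between powers of $\GG_a$ and of $\wh\GG_a$, respectively. Iterated commutators are left-normed.

\section{Definitions and reductions}\label{s:red}

\subsection{Formal Lie groups and buds}

A \emph{formal group} is a group structure on the formal spectrum of a complete Noetherian local $k$-algebra with residue field $k$. It is a \emph{formal Lie group} if the algebra is a power series ring. A formal group $G$ is the union of the finite group schemes $G[r]$, so it has points in any $k$-algebra. We use freely the theory of subgroups and quotients \cite{Di2}. In particular, $G_\red$ is a formal Lie group, and a surjection of formal Lie groups with Lie kernel has a section as a map of pointed formal schemes.

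An \emph{isogeny} is a surjection with finite kernel, and ``isogenous'' refers to the equivalence relation generated by isogenies. An isogeny of formal Lie groups divides a power of Frobenius. Hence if $G$ and $G'$ are isogenous, some Frobenius twist of $G$ is a quotient of $G'$ by a finite normal subgroup.

A \emph{$d$-parameter $n$-bud law} is a $d$-tuple in $k[x_1,\dots,x_d,y_1,\dots,y_d]/(x,y)^{n+1}$ satisfying the identity and associativity axioms to order $n$. The $n$-bud of $G$ is determined by $G[r]$ when $p^r>n$, and it determines $G[r]$ when $n\geq 3dp^r$. So $G$ is a limit of algebraic groups exactly when each of its buds comes from an algebraic group.

\subsection{Review of Dieudonn\'e's theory}

A commutative formal Lie group admits isogenies to and from a product of a $p$-divisible formal group and the completion of a Witt product \cite{Ma}. A commutative unipotent algebraic group admits isogenies to and from a Witt product \cite[VII \S2]{Se}.

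\begin{lem}\label{gen}
Let the algebraic group $N$ be generated by morphisms $f_i\colon Y_i\to N$ from smooth irreducible varieties, with $f_i(y_i)=1$. Then $\wh N$ is generated by the formal germs of the $f_i$ at the $y_i$.
\end{lem}

\begin{proof}
Some product of the $f_i^{\pm1}$ is dominant. It is injective on completed local rings by Zariski's subspace theorem \cite[\S10]{Ab}.
\end{proof}

Let $H$ be an affine algebraic group. A homomorphism from a formal Lie group $G$ to $H$ is \emph{dense} if it is injective on functions. A closed condition on $H$ that holds on $G$ then holds everywhere. Any homomorphism $G\to H$ is dense in a unique algebraic subgroup, the \emph{closure} of its image.

\begin{lem}[Dieudonn\'e]\label{dieu}
Let $G$ be a formal Lie group.
\begin{enumerate}
\item If $G\subset\wh H$ is dense, then $H$ normalizes $G$, and $[G,G]$ is the completion of $[H,H]$.
\item The quotient of $G$ by its reduced center is a dense subgroup of $\wh H$ for some affine algebraic group $H$.
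\end{enumerate}
\end{lem}

\begin{proof}
(1) By density, $H$ normalizes $G$ and $[G,G]$ and acts trivially on their quotient. So the commutator map $H\times H[r]\to H[r]$ sends $G\times H[r]$ into $[G,G]$. By density again, it sends $H\times H[r]$ there. Now use \ref{gen}.

(2) The kernels of the conjugation actions of $G$ on its infinitesimal neighborhoods decrease to the center $Z(G)$, and by Noetherianity they reach it. So $G/Z(G)$ is dense in some $\wh H$. A Frobenius twist of $G/Z(G)_\red$ is the quotient of $G/Z(G)$ by a finite normal subgroup $K$. By density $K$ is normal in $H$, and we use a twist of $H/K$.
\end{proof}

\subsection{The $p$-divisible part}

\begin{lem}\label{ss}
Let $S$ be semisimple and simply connected. Every central extension $E$ of $\wh S$ by a commutative formal Lie group $Z$ splits.
\end{lem}

\begin{proof}
The adjoint action of $\wh S$ on $\Lie E$ extends to $S$ \cite[II.1.20]{Ja}. The module $\Lie S$ is a sum of Weyl modules with nonzero highest weights, so it has neither nonzero homomorphisms to, nor nonsplit extensions by, a trivial module \cite[II.4.13]{Ja}. Thus $\Lie Z$ has an $S$-stable complement $\mathfrak s$, which is an ideal. The $p$-operation followed by projection is a $p$-linear invariant map $\mathfrak s\to\Lie Z$, so it vanishes. Hence $\mathfrak s$ defines a normal subgroup $E_1\subset E$ mapping isomorphically to $S[1]$. Repeat the argument with $E/E_1$, and so on. The union of the resulting subgroups is a complement to $Z$.
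\end{proof}

\begin{lem}\label{split}
Let $\ol G\subset\wh H$ be a dense Lie subgroup, $R$ the unipotent radical of $H$, and $\ol R=(\ol G\cap\wh R)_\red$. Let $G$ be a central extension of $\ol G$ by a commutative formal Lie group. If some normal Lie subgroup of $G$ maps isogenously onto $\ol R$, then some Lie subgroup of $G$ maps isogenously onto $\ol G$.
\end{lem}

\begin{proof}
Dividing by the given subgroup, we get a central extension of $\ol G/\ol R$. By \ref{dieu}, this last group receives an isogeny from $\wh S\times\wh T$, with $S$ as in \ref{ss} and $T$ a torus. It suffices to split the pullback. It splits over $\wh S$. Over $\wh T$ it is commutative, since a biadditive map on a $p$-divisible formal group vanishes, and a commutative extension of a formal torus by a formal Lie group splits. The two splittings commute because $\wh S$ is perfect.
\end{proof}

\begin{prop}\label{reduction}
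Every formal Lie group $G$ is isogenous to $X(G)\times\wh T\times G_0$, where $T$ is a torus and $G_0$ is a central extension of a dense Lie subgroup $\ol G\subset\wh H$ by the completion of a Witt product $Z$.
\end{prop}

\begin{proof}
By \ref{dieu}, after dividing by a finite central subgroup, $G$ is a central extension of such a $\ol G$ by $X\times\wh Z$, with $X$ isogenous to $X(G)\times\wh T$. So $G$ is the fibered product over $\ol G$ of $G_0=G/X$ and $G_1=G/\wh Z$. It suffices to check the hypothesis of \ref{split} for $G_1$.

The preimage $R_1\subset G_1$ of $\ol R$ is nilpotent. Its commutator subgroup has finite exponent, since each later quotient of its lower central series is generated by a multiadditive map on $\ol R$. Let $R'\subset R_1$ be the preimage of the largest Lie subgroup of finite exponent in $R_1^\ab$. Then $R'$ is normal in $G_1$, and it has finite exponent, so $R'\cap X$ is finite. The quotient $R_1/R'X$ is $p$-divisible and of finite exponent, hence trivial.
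\end{proof}

\section{Central extensions by Witt vectors}\label{s:ext}

We fix $n\geq1$ throughout this section. The prime $p$ is arbitrary until \S\ref{ss:three}.

\subsection{Cochains and crossed modules}\label{ss:cochains}

Let $\Gamma$ be an affine algebraic group or a formal Lie group. We write $C^\bullet(\Gamma)$ for the complex of normalized cochains $\Gamma^i\to W_n$, with trivial action, and $\rH^i(\Gamma)$ for its cohomology. These are left modules over the Noetherian ring $\Lambda=W_n(k)[F]$, and in the formal case over $\wh\Lambda=W_n(k)[[F]]$. Boldface indicates that $F$ has been inverted, as in $\bC$ and $\bH$. The ring $\bK=\wh\Lambda[F^{-1}]$ is flat over $\Lambda[F^{-1}]$, and $\bK\otimes{}$ will denote the corresponding base change. A purely inseparable isogeny induces an isomorphism on $\bH^i$, because Frobenius does.

For $\Gamma$ affine algebraic, let $\Delta(\Gamma)$ be the subgroup generated by commutators and tori, and let $A(\Gamma)=\Gamma/\Delta(\Gamma)$. Put
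\[
 Y(\Gamma)=\rH^2\bigl(C^\bullet(\Gamma)/C^\bullet(A(\Gamma))\bigr),
\]
so that there is an exact sequence
\[\tag{$*$}
 \rH^2(A(\Gamma))\to\rH^2(\Gamma)\to Y(\Gamma)\xrightarrow{\partial}\rH^3(A(\Gamma))\to \rH^3(\Gamma).
\]
We define $Y(\wh\Gamma)$ in the same way, using the completions of $\Gamma$ and $A(\Gamma)$. Tori have no cohomology, so we could equally use $\Gamma^\ab$ and $[\Gamma,\Gamma]$ in place of $A(\Gamma)$ and $\Delta(\Gamma)$.

A \emph{crossed module over $\Gamma$ with kernel $M$} is a central extension $E$ of $\Delta(\Gamma)$ by $M$, together with an action of $\Gamma$ on $E$ which is trivial on $M$, lifts conjugation on $\Delta(\Gamma)$, and extends the conjugation action of $\Delta(\Gamma)$ on $E$. If $\Gamma$ is solvable, then $Y(\Gamma)$ classifies crossed modules with kernel $W_n$. For every $\Gamma$, the group $Y(\wh\Gamma)$ classifies formal ones with kernel $\wh W_n$.

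This is Loday's description of relative cohomology \cite{Lo}. It is given by formulas, which apply here because $\Gamma\to A(\Gamma)$ has a section in both cases. Explicitly, a $2$-cochain whose coboundary comes from $A(\Gamma)$ defines a product on $W_n\times\Gamma$ which is associative whenever one factor lies over $\Delta(\Gamma)$, and one takes $E=W_n\times\Delta(\Gamma)$. The class $\partial y$ is the usual obstruction class of the crossed module $y$.

\begin{defn}
For $y$ in $Y(\Gamma)$ or $Y(\wh\Gamma)$, let $\xi$ be a cocycle representing $\partial y$. The \emph{Jacobi form} of $y$ is the alternating triadditive map
\[
 J(y)(x_1,x_2,x_3)=\sum\nolimits_\sigma\sgn(\sigma)\,\xi(x_{\sigma1},x_{\sigma2},x_{\sigma3}).
\]
\end{defn}

In other words, $J(y)(x_1,x_2,x_3)$ is the pullback of $\partial y$ to $\ZZ^3$ along $(x_1,x_2,x_3)$, evaluated on the fundamental class.

\begin{rk}\label{graded}
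A \emph{grading} of a solvable group $\Phi=T\ltimes U$ is an action of $\GG_m$ on the unipotent part $U$ which commutes with the torus $T$ and contracts $U$ to the identity. For example, Witt products are graded by Teichm\"uller multiplication. Cochains then decompose by weight $w\in p^{-n}\ZZ_{\geq 0}$, and $F$ multiplies weights by $p$. We have
\[
 \rH^i(\wh\Phi)=\prod\nolimits_w\rH^i(\Phi)_w,\qquad Y(\wh\Phi)=\prod\nolimits_wY(\Phi)_w.
\]
Indeed, by d\'evissage we may take $n=1$, and then both sides of the first formula are the $T$-invariants in $\prod_w\rH^i(U)_w$. For $i>0$, and for $Y$, only positive weights occur. Consequently, if $Y'$ is a finitely generated graded submodule of one of these modules, then $\prod_wY'_w=\wh\Lambda Y'$.
\end{rk}

\subsection{Restriction to a Borel subgroup}

\begin{prop}\label{borel}
Let $B$ be a Borel subgroup of the affine algebraic group $H$.
\begin{enumerate}
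\item $A(B)=A(H)$ and $Y(B)=Y(H)$.
\item Every \'etale isogeny onto $B$ whose kernel is a $p$-group is the restriction of an \'etale isogeny onto $H$.
\item The map $\bY(\wh H)\to\bY(\wh B)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
By Kempf's vanishing theorem and d\'evissage, $\rH^i(H)=\rH^i(B)$ for all $i$ and $n$ \cite[\S2]{CPSK}. This gives (1). It also gives (2), since a central extension by $\ZZ/p^n$ is the same as one by $W_n$ with a splitting of its pushout along $F-1$.

For (3), by $(*)$ it suffices to show that $\bH^2(\wh H)\to\bH^2(\wh B)$ is injective. Let $G$ be a central extension of $\wh H$ by $\wh W_n$ with a splitting $s$ over $\wh B$, and let $R$ be the unipotent radical of $H$. Fix $r$, and let $\mathcal H$ be the closure of the image of $\wh H$ in $\Aut(G[r])\times H$. It acts on the affine scheme of homomorphisms $R[r]\to G[r]$ lifting the inclusion of $R[r]$, and $\wh B$ fixes the point $s$.

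By \ref{dieu}, $[\mathcal H,\mathcal H]\to[H,H]$ is an \'etale isogeny. So $s$ is fixed by a Borel subgroup of $[\mathcal H,\mathcal H]$. Its orbit under $[\mathcal H,\mathcal H]$ is then complete and lies in an affine scheme, so it is a point. Since $\wh B$ and the completion of $[H,H]$ generate $\wh H$, the subgroup $s(\wh R)$ is normal in $G$. By \ref{split}, the class of $G$ is killed by an isogeny, so it vanishes in $\bH^2(\wh H)$.
\end{proof}

\subsection{A finiteness theorem}

The induction in the next proof is modeled on Ganea's exact sequence \cite{Ga}.

\begin{thm}\label{fg}
For a solvable affine algebraic group $\Phi=T\ltimes U$, the kernel $Y^0(\Phi)$ of $J$ on $Y(\Phi)$ is a finitely generated $\Lambda$-module.
\end{thm}

\begin{proof}
Using $0\to W_{n-1}\to W_n\to\GG_a\to0$, we reduce to $n=1$. For a unipotent algebraic group $N$, the $k[F]$-module $\Hom(N,\GG_a)$ is free of finite rank. If $N$ is commutative, $\Ext(N,\GG_a)$ is finitely generated too. This follows by d\'evissage from the case $N=\GG_a$, which is Lazard's lemma on symmetric $2$-cocycles \cite{La1}. We induct on the nilpotency class $c$ of $U$.

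Suppose that $U$ is commutative. Then $U=A(\Phi)\times U'$, where $T$ has no zero weight on $U'$, and $Y(\Phi)=\rH^2(U')^T$. The commutator maps this module to the $T$-invariants in $\Hom(U',\GG_a)^{\otimes2}$, with finitely generated kernel. These invariants are finitely generated, since for nonzero characters $\chi$, $\chi'$ the equation $p^a\chi+p^b\chi'=0$ determines $a-b$.

Now let $c\geq2$, and let $N$ be the last nontrivial term of the lower central series of $U$. A crossed module $E$ defines a biadditive map
\[
 b\colon N\times U\to\GG_a,\qquad b(x,g)=\tilde x\cdot{}^g\tilde x^{-1},
\]
where $\tilde x\in E$ lifts $x$. It vanishes on $N\times N$, so the preimage of $N$ in $E$ has a class in $\Ext(N,\GG_a)$. If this class and $b$ both vanish, we may choose a $T$-equivariant splitting over $N$. Its image is $\Phi$-stable, and dividing by it shows that $E$ comes from $Y(\Phi/N)$, with the same Jacobi form. So it suffices to show that the maps $b$ arising from $Y^0(\Phi)$ lie in a finitely generated module.

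Let $L=\Hom(U,\GG_a)$, with $k[F]$-basis $(g_j)$, and say that $F^tg_j$ has \emph{level} $t$. The map $b$ is determined by
\[
 \Theta(x_1,\dots,x_c,z)=b([x_1,\dots,x_c],z),\qquad\Theta\in L^{\otimes(c+1)}.
\]
Composition with the $c$-fold commutator is a $k[F]$-linear map $\Hom(N,\GG_a)\to L^{\otimes c}$ with finitely generated source. So there is a constant $l$, independent of $b$, such that in every monomial of $\Theta$ the first $c$ levels differ by at most $l$.

Suppose that the Jacobi form vanishes, and let $x_1,\dots,x_c,z\in U(k)$. The obstruction class then dies under the corresponding map $\ZZ^{c+1}\to A(\Phi)(k)$. So $E(k)$, with its action, comes from a central extension of $\Phi(k)\times_{A(\Phi)(k)}\ZZ^{c+1}$. In that extension, lifts of our elements generate a group of class at most $c+1$, and $\Theta$ is their $(c+1)$-fold commutator. Hence $\Theta$ satisfies the multilinear identities of Lie rings. In particular, $\Theta(x_1,\dots,x_c,z)$ is a fixed integral combination of the $\Theta(z,x_{\sigma1},\dots,x_{\sigma c})$.

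As $c\geq2$, the last level of each monomial of $\Theta$ is therefore within $l$ of one of the others. So all its levels differ by at most $2l$. Such monomials span a finitely generated $k[F]$-module.
\end{proof}

\subsection{Algebraization of crossed modules}

\begin{lem}\label{cover}
For every solvable affine algebraic group $B=T\ltimes U$ there are a graded group $\Phi=T\ltimes U'$ and a surjection $\Phi\to B$ which is the identity on $T$.
\end{lem}

\begin{proof}
Make $B$ upper triangular, with $T$ diagonal. Let $U'$ be the reduced group of morphisms $\varphi\colon\mathbb A^1\to U$ with $\varphi(0)=1$ and $\deg\varphi_{ij}\leq l(j-i)$. Rescaling $\mathbb A^1$ contracts $U'$ to the identity and commutes with conjugation by $T$. Since $U$ is an affine space, evaluation at $1$ is surjective for large $l$.
\end{proof}

\begin{lem}\label{embed}
Let $C\to A$ be a homomorphism of commutative unipotent algebraic groups with finite kernel. Then it lifts to an embedding $C\to A'$ for some isogeny $A'\to A$.
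\end{lem}

\begin{proof}
Choose $l$ such that $V^l$ kills $A$ and $C$, and embed $C$ in a power $W$ of $W_l$. Let $Q$ be the quotient of $A\times W$ by the diagonal copy of $C$. The image of $W$ in $Q$ admits an isogeny to $W$. This extends to $Q$, because $W_l$ is injective among commutative affine group schemes killed by $V^l$ \cite[V \S1]{DG}. Take for $A'$ the reduced identity component of the kernel of $A\times W\to Q\to W$.
\end{proof}

\begin{thm}\label{key}
Let $H$ be an affine algebraic group, and let $y\in Y(\wh H)$ satisfy $J(y)=0$. Then there is an \'etale isogeny $H'\to H$ such that $y$ lies in the image of $\bK\otimes\bY(H')\to\bY(\wh H)$.
\end{thm}

The isogeny is related to Kamgarpour's \emph{true commutator} \cite{Ka}, an \'etale cover of $[H,H]$ to which the commutator map lifts.

\begin{proof}
By \ref{borel}, we may assume that $H=B$ is solvable, provided that the isogeny we find has a $p$-group as kernel. Let $\pi\colon\Phi\to B$ be as in \ref{cover}. The form $J$ respects weights, so by \ref{graded} and \ref{fg},
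\[
 \pi^*y=h_1y_1+\dots+h_my_m,\qquad h_i\in\wh\Lambda,\quad y_i\in Y(\Phi).
\]
Let $E$ be the formal crossed module of $y$, and let $E_0$ be the algebraic crossed module over $\Phi$ with kernel $W_n^m$ and class $(y_i)$. The displayed equality gives a $\wh\Phi$-equivariant homomorphism $\psi\colon\wh E_0\to E$ covering $\pi$. We shall descend $E_0$.

Let $K$ and $K_1$ be the reduced identity components of $\ker\pi$ and of $\ker\pi\cap\Delta(\Phi)$. Let $Q\subset E_0$ be the preimage of $K_1$. Let $N\subset Q$ be the $\Phi$-stable algebraic subgroup generated by the elements
\[
 {}^\kappa e\cdot e^{-1}\quad(\kappa\in K,\ e\in E_0)\qquad\text{and}\qquad{}^gq\cdot q^{-1}\quad(g\in\Phi,\ q\in Q).
\]
The group $\wh K$ acts trivially on $E$, and $\psi(\wh Q)$ lies in $\wh W_n$, where $\wh\Phi$ acts trivially. So $\psi$ kills $\wh N$ by \ref{gen}. Now $E_1=E_0/N$ is a crossed module over $B_1=\Phi/K_1$, whose kernel $M=Q/N$ is a commutative unipotent algebraic group.

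The subgroup $C=K/K_1$ is central in $B_1$, acts trivially on $E_1$, and maps to $A(B_1)$ with finite kernel. Choose $C\subset A'\to A(B_1)$ as in \ref{embed}, and put
\[
 B'=(B_1\times_{A(B_1)}A')/C.
\]
Then $\Delta(B')=\Delta(B_1)$, so $E_1$ is a crossed module over $B'$. The map $B'\to B$ is an isogeny with unipotent kernel. By construction, the pullback of $E$ to $\wh B'$ is the pushout of $\wh E_1$ along the map $\wh M\to\wh W_n$ induced by $\psi$.

Choose an isogeny from $M$ to a Witt product and apply \ref{graded} to $\rH^1$. We see that, after inverting $F$, every homomorphism $\wh M\to\wh W_n$ is a $\bK$-linear combination of algebraic ones. Thus $y$ comes from $\bK\otimes\bY(B')$. Finally, dividing $B'$ by the identity component of $\ker(B'\to B)$ does not change $\bY(B')$, and it makes the isogeny \'etale.
\end{proof}

\subsection{Commutative groups in degree $3$}\label{ss:three}

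\begin{prop}\label{inj}
Let $p$ be odd. Let $A_0=\prod_jW_j^{d_j}$ and $A=\prod_jW_j^{m_j}$, and let $u\colon\wh A_0\to A$ be a product of dense homomorphisms $u_j\colon\wh W_j^{d_j}\to W_j^{m_j}$. Then
\[
 u^*\colon\bK\otimes\bH^3(A)\to\bH^3(\wh A_0)
\]
is injective.
\end{prop}

\begin{proof}
Let $L_j=\Hom(W_j^{m_j},\GG_a)[F^{-1}]$.

\emph{Step 1: multiadditive maps.} Let $e\geq2$. An element $\tau$ of $\bK\otimes(L_{j_1}\otimes_k\dots\otimes_kL_{j_e})$ defines, after multiplication by a power of $F$, a formal multiadditive map. We claim that $\tau=0$ if this map vanishes on the images of the $u_{j}$. When any one argument lies in a Frobenius kernel, large powers of $F$ contribute nothing, so the map is polynomial in the other arguments. By density we may therefore replace the image of $u_j$ by $\wh W_j^{m_j}$ in one argument at a time. Thus the formal map vanishes identically. But the tensor product is free over $k[F^{\pm1}]$ on a set of monomials with disjoint $F$-orbits, so $\tau=0$.

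\emph{Step 2: coefficients in $\GG_a$.} The Cartier dual of $\wh W_j$ is the kernel of $F^j$ on the full Witt group. So the distribution algebra of $W_j$ is $k[y_0,y_1,\dots]/(y_i^{p^j})$, with $y_i$ of weight $p^i$. Hence the cohomology of $W_j$ is the free graded-commutative algebra on classes of degree $1$ and weight $p^i$, and classes of degree $2$ and weight $p^{i+j}$. The latter are the Frobenius twists of the class of the extension $W_{j+1}$, that is, the $j$th Bocksteins $\beta_j$ of the former. By the K\"unneth formula,
\[
 \bH^*(A,\GG_a)=\bigotimes\nolimits_j\bigl({\textstyle\bigwedge}L_j\otimes\operatorname{Sym}(\beta_jL_j)\bigr),
\]
and similarly for $A_0$. In degrees $3$ and $4$, every multihomogeneous summand has at least two factors, and no symmetric power above the second occurs. Since $p$ is odd, antisymmetrization and symmetrization embed the summand in a tensor product as in Step 1, compatibly with $u^*$. So $u^*$ is injective on $\bK\otimes\bH^i(A,\GG_a)$ for $i=3$ and $4$.

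\emph{Step 3: Bocksteins.} Consider the map $\bK\otimes\bC^\bullet(A)\to\prod_w\bC^\bullet(A_0)_w$ induced by $u$. Both sides are complexes of free $\ZZ/p^n$-modules, and their reductions modulo $p$ are the complexes for $n=1$. We compare their Bockstein spectral sequences, whose pages are $E_t=Z_t/B_t$ for $1\leq t\leq n$. The differentials are derivations, and Koszul complexes are exact. So on both sides $E_t$ is the part of the cohomology in Step 2 involving only indices $j\geq t$. Thus the map is injective on $E_t^3$ and $E_t^4$.

Let $x\in E_1^3$ map into $B_t$. Injectivity in degree $4$ shows successively that $\beta_1x,\dots,\beta_{t-1}x$ vanish, and injectivity in degree $3$ then gives $x\in B_t$. The third cohomology of each complex has a natural filtration with quotients $Z_{n-i}/B_{i+1}$, $0\leq i<n$. We have just seen that the map is injective on these quotients.
\end{proof}

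\section{Structure and approximation: odd characteristic}\label{s:odd}

Throughout this section $p$ is odd.

\subsection{The structure theorem}

Fix an affine algebraic group $H$, a torus $T_0$, Witt products $A_0$, $M$ and $Z$, and an algebraic $2$-cocycle $c\colon H\times H\to M$. Consider the commutative data
\[
 u\colon\wh T_0\times\wh A_0\to\wh H^\ab,\qquad h\colon\wh M\to\wh Z,\qquad\beta\colon\wh A_0\times\wh A_0\to\wh Z,
\]
where $u$ and $h$ are homomorphisms and $\beta$ is a $2$-cocycle.

\begin{defn}
We write $G(u,h,\beta)$ for the central extension of $\wh H\times_{\wh H^\ab}(\wh T_0\times\wh A_0)$ by $\wh Z$ with cocycle $h\circ c+\beta$.
\end{defn}

\begin{thm}\label{structure}
Every formal Lie group $G$ is isogenous to a product $X(G)\times G(u,h,\beta)$.
\end{thm}

\begin{proof}
A torus factor can be absorbed into $H$ and $T_0$. So by \ref{reduction} we may assume that $G$ is a central extension of a dense subgroup $\ol G\subset\wh H$ by $\wh Z$. Let $D=[H,H]$, so that $\wh D\subset\ol G$ by \ref{dieu}. The preimage of $\wh D$ in $G$ is $E=[G,G]\wh Z$.

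\emph{The group $H$ acts on $E$.} The closure $\mathcal H$ of the image of $G$ in $\Aut(G[s])\times H$ maps onto $H$. By density, the kernel of $\mathcal H\to H$ acts trivially on $Z[s]$ and on $\ol G[s]$. It therefore fixes the subgroup generated by $Z[s]$ and the commutators of $G[s]$. This subgroup contains any given $E[r]$ for large $s$. So $H$ acts on each $E[r]$, compatibly. In particular $E$ is a crossed module over $\wh H$, and each factor $W_n$ of $Z$ gives a class $y\in Y(\wh H)$. Over $\ol G$ this class comes from the extension $G$. Hence $\partial y$ vanishes on $\ol G/\wh D$.

\emph{The Jacobi form vanishes.} For any $k$-algebra $S$, the map $E(S)\to H(S)$ is an abstract crossed module with cokernel $H(S)/\wh D(S)$, and the image of $\wh H(S)$ is central in this cokernel. So elements $x_1,x_2\in\wh H(S)$ and $x_3\in H(S)$ define a map from $\ZZ^3$ to the cokernel. Pulling back the obstruction class extends $J(y)$ to a morphism on $\wh H\times\wh H\times H$. Being alternating, $J(y)$ is thus regular in any one variable when the other two lie in a Frobenius kernel. It vanishes on $\ol G\times\ol G\times\ol G$. Applying density three times gives $J(y)=0$.

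By \ref{key}, after replacing $H$ by an \'etale cover, each of the finitely many classes $y$ comes from $\bK\otimes\bY(H)$.

\emph{Normalizing the abelianization.} Choose an isogeny $\wh T_0\times\wh A_0\to\ol G/\wh D$ with $A_0=\prod_jW_j^{d_j}$. The closure of the image of $\wh W_j^{d_j}$ in $A(H)$ is killed by $p^j$. So it receives an isogeny from a product of groups $W_i$ with $i\leq j$, say $m_j$ of them. After composing with a power of Frobenius, the map from $\wh W_j^{d_j}$ lifts to this product, and then further to $u_j\colon\wh W_j^{d_j}\to W_j^{m_j}$. The map $u_j$ is dense modulo $p$, hence dense.

Let $A=\prod_jW_j^{m_j}$, which maps onto $A(H)$. Replace $H$ by $H\times_{A(H)}A$, and replace $G$ by its pullback along $\wh T_0\times\wh A_0\to\ol G/\wh D$. Now $A(H)=A$, the group $\ol G$ is the fibered product in the definition of $G(u,h,\beta)$, and \ref{inj} applies.

\emph{Conclusion.} Let $\tilde y\in\bK\otimes\bY(H)$ map to $y$. Then $\partial\tilde y=0$ by \ref{inj}. By $(*)$ and flatness, $\tilde y$ comes from an element $\sum h_i\otimes c_i$ of $\bK\otimes\bH^2(H)$. On $\ol G$, the class $\sum h_ic_i$ and the corresponding component of the class of $G$ have the same image $y$ in the relative group. So they differ by a class from $\bH^2(\wh A_0)$. It remains to multiply by a power $F^e$ to clear denominators, and this replaces $G$ by $G/Z[e]$.
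\end{proof}

\subsection{Approximation}

\begin{lem}\label{homdense}
Let $A_1$ be the product of a torus and a Witt product, and let $A_2$ be a commutative affine algebraic group. Every homomorphism $\wh A_1\to\wh A_2$ agrees on $A_1[r]$ with a homomorphism $A_1\to A_2$.
\end{lem}

\begin{proof}
We may treat tori and unipotent groups separately. For tori, use the density of $\ZZ$ in $\ZZ_p$. A unipotent $A_2$ is the kernel of a map of Witt products. The right $W(k)[F]$-module $\Hom(W_j,W_l)$ is finitely generated, with $F$-adic completion $\Hom(\wh W_j,\wh W_l)$. Completion is exact on finitely generated modules, and the lemma follows.
\end{proof}

\begin{thm}\label{approx}
Let $G$ be a formal Lie group. There is a formal Lie group $X$, isogenous to $X(G)$, such that for every $r$
\[
 G[r]\simeq\bigl((X\times\wh P)/K\bigr)[r]
\]
for some affine algebraic group $P$ and some finite subgroup $K\subset X\times\wh P$ normalized by $P$. If the Newton polygon of $X(G)$ is symmetric, then $X$ may be taken to be the completion of an abelian variety.
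\end{thm}

\begin{proof}
Take $X=X(G)$, or in the symmetric case an isogenous completion of an abelian variety \cite{Ta}. By \ref{structure}, after a harmless Frobenius twist, $G=(X\times G')/K$, where $G'=G(u,h,\beta)$ and $K\subset X[s]\times G'[s]$ for some $s$. The group $G[r]$ is determined by $K$ and $(X\times G')[r+s]$. If $u'$, $h'$ and $\beta'$ are algebraic data agreeing with $u$, $h$ and $\beta$ on the $(r+s)$th Frobenius kernels, they define an affine algebraic group $P$ with $P[r+s]=G'[r+s]$. We must choose them so that $P$ normalizes $K$.

Let $\omega(x,y)=\beta(x,y)-\beta(y,x)$, a biadditive map. For any biadditive map on $\wh A_0\times\wh A_0$, let a superscript $\leq d$ denote the sum of its components of weight at most $d$ in $y$. Choose $d$ so that components of larger weight vanish for $y\in A_0[s]$. Then $\omega^{\leq d}$ is a homomorphism from $\wh A_0$ to the affine group scheme $\mathcal E$, of finite type, of homomorphisms $A_0\to Z$ of weight at most $d$. Conjugation by a point of $G'$ over $(g,x)$ acts on $G'[s]$ by
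\[
 (z',g',x')\mapsto\bigl(z'+h\bigl(c(g,g')-c(gg'g^{-1},g)\bigr)+\omega^{\leq d}(x,x'),\ gg'g^{-1},\ x'\bigr).
\]
This formula makes sense for any point of $H\times\mathcal E$, and it involves $h$ only on $M[s]$. Let $A_2$ be the closure of the image of $(u,\omega^{\leq d})$ in $H^\ab\times\mathcal E$. Its preimage in $H\times\mathcal E$ is the closure of the image of $G'$, so it preserves $K$.

Take $N>2d$ large. Let $\beta_N$ be the part of $\beta$ of weight at most $N$; it is an algebraic cocycle, with commutator $\omega_N$. By \ref{homdense}, choose $h'$ close to $h$, and choose
\[
 (u',\omega')\colon T_0\times A_0\to A_2
\]
so close to $(u,\omega^{\leq d})$ that $\omega'-\omega^{\leq d}$ has weight greater than $N$ in $x$. The polynomial biadditive map $\delta=\omega'-\omega_N^{\leq d}$ has weight at most $d$ in $y$ and greater than $N-d$ in $x$. So $\beta'=\beta_N+\delta$ is an algebraic cocycle close to $\beta$, and the part of its commutator of weight at most $d$ in $y$ is exactly $\omega'$. The resulting group $P$ acts on $G'[s]$ through the preimage of $A_2$, as required.
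\end{proof}

\begin{rk}\label{exponent}
A unipotent subgroup scheme of an affine algebraic group of dimension at most $d$ is killed by $p^{2d}$. Indeed, the unipotent radical is killed by $p^d$, and a unipotent subgroup scheme of the reductive quotient embeds in $\mathrm{GL}_d$ by the adjoint representation.
\end{rk}

\begin{thm}\label{manin}
A formal Lie group $G$ is a limit of algebraic groups if and only if the Newton polygon of $X(G)$ is symmetric. It is a limit of affine algebraic groups if and only if $X(G)=0$.
\end{thm}

\begin{proof}
Both conditions are sufficient by \ref{approx}, and the second is necessary by \ref{exponent}.

For the necessity of the first, let $X=X(G)$ and $d=\dim G$. Fix $s$, and let $P$ be an algebraic group with $P[r]=G[r]$, where $r$ is large in terms of $G$ and $s$. There is a central semiabelian variety in $P$ with affine quotient \cite{Br}. Let $X'$ be the complement to the multiplicative part of its completion. This is a $p$-divisible group with symmetric Newton polygon and height at most $2d$. For large $r$ we have $X[s]\subset p^{2d}X[r]$, so $X[s]\subset X'$ by \ref{exponent}.

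Conversely, choose $a$ such that $p^a$ sends the nonmultiplicative part of the center of $G$ into $X$. We have $X'[s]\subset p^aX'[s+2da]$. For large $r$, the centralizer of $G[r]$ in $G[s+2da]$ is central in $G$. Hence $X'[s]\subset X$.

Thus $X[s]=X'[s]$. Taking $s$ large, the $p^m$-torsion subgroups of $X$ and $X'$ agree for any prescribed $m$. For $m$ large this implies $X\simeq X'$ \cite[1.7]{Oo}.
\end{proof}

\subsection{The tower of buds}

The $d$-parameter $n$-bud laws form an affine scheme of finite type over $\FF_p$. The moduli stack of $n$-buds is its quotient by changes of coordinates.

\begin{thm}\label{ML}
For all $d$ and $n$ there is an integer $N$, computable from $p$, $d$ and $n$, such that over any algebraically closed field of characteristic $p$, a $d$-parameter $n$-bud which extends to an $N$-bud extends to a formal Lie group. The $n$-bud laws coming from formal Lie groups form a computable constructible set, and so do those coming from affine algebraic groups.
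\end{thm}

\begin{proof}
Fix $r$ with $p^r>n$. We use the following conditions on an $n$-bud law $x$.
\begin{itemize}
\item[$\varphi_N$:] $x$ extends to an $N$-bud law.
\item[$\psi_l$:] $x$ is isomorphic to the $n$-bud of $(X\times\wh P)/K$, where $X$ is a commutative formal Lie group of dimension at most $l$, the group $P\subset\mathrm{GL}_l$ is smooth and defined by equations of degree at most $l$, and $K\subset X[l]\times P[l]$ is normalized by $P$.
\end{itemize}
Only $X[r+l]$ matters in $\psi_l$, and every commutative bud extends \cite{La2}. So both conditions are first-order formulas that can be written down effectively. Each $\psi_l$ implies that $x$ extends to a formal Lie group.

An uncountable algebraically closed field is $\aleph_1$-saturated. So over such a field, a law satisfying all the $\varphi_N$ extends to a formal Lie group, and then satisfies some $\psi_l$ by \ref{approx}. By compactness, $\varphi_N$ implies $\psi_l$ for some $N$ and $l$. The theory of algebraically closed fields of characteristic $p$ is complete and has effective quantifier elimination. So this implication holds over every such field, a suitable pair $(N,l)$ can be found by search, and $\varphi_N$ defines the desired set.

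For affine groups, require $X=0$ in $\psi_l$. Require in $\varphi_N$ that $p^{2d}$ kill every commutative unipotent subgroup scheme of the Frobenius kernels determined by the $N$-bud. The buds of affine groups satisfy the new $\varphi_N$ by \ref{exponent}. A law satisfying all of them extends to a group with $X(G)=0$, and the same argument applies.
\end{proof}

Since $G[1]$ carries the same information as the restricted Lie algebra of $G$, we obtain the following.

\begin{cor}\label{lie}
Among restricted Lie algebras of dimension $d$, those of formal Lie groups and those of affine algebraic groups form computable constructible sets. In particular, over $\ol\FF_p$ both properties are decidable. \qed
\end{cor}

\section{Characteristic $2$}\label{s:two}

We now take $p=2$. Step 2 of the proof of \ref{inj} then fails, because a quadratic form can be additive. In group-theoretic terms, the identity $[g,g^{2^j}]=1$ can impose an additive condition on $g$. We shall use one such condition for each $j$ to encode polynomial equations.

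\subsection{Rigidification}

\begin{lem}\label{pin}
For every affine algebraic group $H$ there are a torus $S$ and a unipotent algebraic group $N$ with an action of $S\times H$ with the following property. Let $G\to H$ be a homomorphism from a formal Lie group, and let $G^\flat=\wh N\rtimes(\wh S\times G)$. If $G^\flat[r]$ is the $r$th Frobenius kernel of an algebraic group, where $r\geq 1$, then there is a homomorphism of algebraic groups $P\to H$ with $P[r]\simeq G[r]$ over $H$.
\end{lem}

\begin{proof}
By Gordeev and Popov \cite[Theorem 1]{GP}, $H$ is the reduced automorphism group of a finite-dimensional nonassociative algebra $\mathcal A$. Let $\mathfrak n$ be the sum of five copies $\mathcal A_1,\dots,\mathcal A_5$ of $\mathcal A$ and four lines $k\varepsilon_i$. Define a bilinear product on $\mathfrak n$ as follows: $\mathcal A_1\times\mathcal A_2\to\mathcal A_5$ is the product of $\mathcal A$; left multiplication by $\varepsilon_i$ is the identity $\mathcal A_i\to\mathcal A_4$ for $i=1,2,3$; left multiplication by $\varepsilon_4$ is the identity $\mathcal A_3\to\mathcal A_5$; and all other products vanish. Let $N$ be $\mathfrak n$ with the law $x+y+xy$.

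Let $S=\GG_m^4$ act on $\mathcal A_1,\dots,\mathcal A_4$ by its four coordinates, and on the other summands so as to preserve the product. The nine weights are nonzero and distinct modulo $2$, and the weights of the $\varepsilon_i$ form a basis of the character group. It follows that the group of graded automorphisms of $\Lie N$ is $S\times\Aut\mathcal A$.

Suppose that $P^\flat[r]=G^\flat[r]$. The identity component $P_1$ of the centralizer of $S[1]$ in $P^\flat$ is smooth \cite[A.8.10]{CGP}, and $P_1[r]=S[r]\times G[r]$. Its adjoint action preserves the weight spaces of $S[1]$, so it gives a homomorphism $P_1\to S\times H$ extending the given one on $P_1[r]$. The map $P_1\to S$ is smooth, and we take for $P$ the identity component of its kernel.
\end{proof}

\subsection{From equations to groups}\label{ss:construction}

Let $\Sigma$ be a finite system of equations of degree at most $2$ in $X_1,\dots,X_s$, $s\geq1$, with coefficients in $\FF_2[t]$. We identify $t$ with $F$ and put $X_0=1$. We first turn $\Sigma$ into a rank condition, by a device familiar from quiver Grassmannians \cite{Re}.

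Let $Q=\GG_a^{(s+1)^2}$ and $Q'=\GG_a^{s+1}$, with coordinates $v_{\alpha\beta}$ and $v'_\alpha$ for $0\leq\alpha,\beta\leq s$. Consider the following homomorphisms $Q\to Q'$:
\[
 v\mapsto(v_{\alpha\beta})_\alpha\quad(0\leq\beta\leq s),\qquad v\mapsto(Fv_{\alpha0})_\alpha,\qquad v\mapsto(0,q(v),0,\dots,0).
\]
Here $q$ runs over the forms $v_{0\alpha}-v_{\alpha0}$ and the linear forms obtained from $\Sigma$ by writing $v_{\alpha\beta}$ for $X_\alpha X_\beta$. The centralizer of $F$ in $k[[F]]$ is $\FF_2[[F]]$. Hence:

\smallskip
\noindent$(**)$ \emph{A vector $v$ over $k[[F]]$ with $v_{00}=1$ is sent by all these maps to right multiples of $(v_{\alpha0})_\alpha$ if and only if $v_{\alpha\beta}=X_\alpha X_\beta$ for a solution $X$ of $\Sigma$ in $\FF_2[[F]]$.}
\smallskip

Put $M=Q\times Q'=\GG_a^m$. Let $\ell_j\colon\GG_a^{d_j}\to M$, for $2\leq j\leq\nu$, be the inclusion of $Q$ ($j=2$), the inclusion of $Q'$ ($j=3$), and the graphs of the maps above ($j\geq4$). Write $\ell_{ji}$, $1\leq i\leq m$, for their components. They commute with $F$. Put $n=\nu+1$ and $Z=W_n^{m-2}$.

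\smallskip
\emph{The algebraic group $H$.} Let $\mathcal U$ be the product, over $1\leq i\leq m$, of the groups of block matrices
\[
 \begin{pmatrix}1&a_i&c_i&z_i\\ &1&b_i&e_i\\ &&1_\nu&\varphi_i\\ &&&1\end{pmatrix},
\]
where $b_i=(b_{ji})_j$ and $c_i=(c_{ji})_j$ are rows of length $\nu$, and $\varphi_i=(\varphi_{ji})_j$ is a column with $\varphi_{ji}=0$ for $j\geq2$. We identify the central subgroup of corner entries $z_i$ with $M$.

Let $\Xi=\prod_{j=2}^\nu W_{j+1}^{d_j}$. For $x\in\Xi$, let $\bar x_j\in\GG_a^{d_j}$ be the initial Witt component of $x_j$, so that $2^jx_j=V^jF^j\bar x_j$. Let $x$ act on $\mathcal U$ through conjugation by the matrices whose only off-diagonal entries are
\[
 \varphi_{ji}(x):=\ell_{ji}F^j\bar x_j,\qquad j\geq2.
\]
This adds $b_i\varphi_i(x)$ to $e_i$ and $c_i\varphi_i(x)$ to $z_i$. For $\tau\in\prod_j\GG_a^{d_j}$, let $c(\tau)$ be the central element of $\mathcal U$ with entries $c_{ji}=\ell_{ji}\tau_j$ for $j\geq 2$. Let $H_0$ be the quotient of $(\mathcal U/M)\rtimes\Xi$ by the central subgroup of elements $c(\tau)\cdot(V^j\tau_j)_j$.

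The commutator subgroup $D_0$ of $H_0$ consists of the entries $c$ and $e$. It is central and killed by $2$, and
\[
 A:=H_0/D_0=\{(a_i,b_i,\varphi_{1i})_i\}\times\prod\nolimits_jW_j^{d_j}.
\]
Let $\GG_m$ act on $\mathcal W=W_n\times Z$ by $(w,y)\mapsto([\lambda]w,[\lambda]^{-1}y)$. Put $H=H_0\times(\GG_m\ltimes\mathcal W)$. It depends only on $\Sigma$, and its commutator subgroup is $D=D_0\times\mathcal W$.

\smallskip
\emph{The formal group $G_X$.} Let $X$ be a solution of $\Sigma$ in $\FF_2[[F]]$. Put $u_3=(X_\alpha)$, and $u_j=(X_\alpha X_\beta)$ for $j\neq3$. Let $h\colon\wh M\to\wh\GG_a^{m-2}$ have components $v_{\alpha\beta}-X_\alpha X_\beta v_{00}$ for $(\alpha,\beta)\neq(0,0)$, and $v'_\alpha-X_\alpha v'_0$ for $\alpha\neq0$. Then $h\ell_ju_j=0$ for all $j$, and $h$ is surjective on Lie algebras.

The symmetric biadditive map
\[
 \sigma_j(x,y)=h\bigl((\ell_{ji}u_jx\cdot\ell_{ji}u_jy)_i\bigr)
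\]
on $\wh\GG_a\times\wh\GG_a$ vanishes on the diagonal, since $\sigma_j(x,x)=h\ell_ju_jFx$. So
\[
 \sigma_j(x,y)=\sum\nolimits_{a<b}\epsilon_{jab}\bigl(x^{2^a}y^{2^b}+x^{2^b}y^{2^a}\bigr),\qquad\epsilon_{jab}\in\{0,1\}^{m-2}.
\]
Using Witt multiplication, define biadditive maps $\theta_j\colon\wh W_{j+1}\times\wh W_{j+1}\to\wh Z$ by
\[
 \theta_j(x,y)=V^{n-1-j}\sum\nolimits_{a<b}\epsilon_{jab}\,F^ax\cdot F^by.
\]
For $\tau\in\wh\GG_a$ they satisfy
\[\tag{$\dagger$}
 \theta_j(V^j\tau,y)-\theta_j(y,V^j\tau)=V^{n-1}\sigma_j(\tau,F^j\bar y).
\]

Let $\Xi_0=\prod_j\wh W_{j+1}$. Lifting the coefficients of the $u_j$ to $0$ and $1$ gives a map $u\colon\Xi_0\to\wh\Xi$. Push $\wh{\mathcal U}\rtimes\Xi_0$ out along $V^{n-1}h\colon\wh M\to\wh Z$, and add the cocycle $\sum_j\theta_j$ to the group law. In the resulting group, the elements $c(u\tau)\cdot(V^j\tau_j)_j$, for $\tau\in\wh\GG_a^{\nu-1}$, form a subgroup commuting with $\wh{\mathcal U}$. The commutator of $c(u\tau)$ with $y\in\Xi_0$ is $V^{n-1}\sum_j\sigma_j(\tau_j,F^j\bar y_j)$. So by $(\dagger)$ this subgroup is central. Let $G_0$ be the quotient by it.

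Finally, the cocycle $((w,y),(w',y'))\mapsto wy'$ defines a central extension of $\GG_m\ltimes\mathcal W$ by $Z$. Let $G_X$ be the central product, over $\wh Z$, of its completion with $G_0$. There is a homomorphism $G_X\to H$ with kernel $\wh Z$.

\begin{rk}\label{rational}
The group $G_X[n]$ and its map to $H$ depend only on the $u_j$ and $h$ modulo $F^n$. The construction works equally well if the $u_j$ and $h$ are multiplied by a unit of $\FF_2[[F]]$. If $X$ lies in $\FF_2[t]_{(t)}$, some unit congruent to $1$ modulo $F^n$ makes them all polynomial. Every step is then algebraic. So in this case $G_X^\flat[n]$ is the $n$th Frobenius kernel of an affine algebraic group.
\end{rk}

\subsection{From groups to solutions}

\begin{prop}\label{extract}
Suppose that $\rho\colon P\to H$ is a homomorphism of algebraic groups with $P[n]\simeq G_X[n]$ over $H$. Then $\Sigma$ has a solution in $\FF_2[t]_{(t)}$.
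\end{prop}

\begin{proof}
\emph{Step 1: the kernel is smooth.} The Lie algebra of $[P,P]$ contains the coefficients of the vectors $(\Ad g-1)\zeta$, for $g\in P[n]$ and $\zeta\in\Lie P$. The commutator of $w=[x]$ and $y=V^i[x']$ is $V^i[x^{2^i}x']$, where $i<n$. So this Lie algebra contains $\Lie Z$. Using the commutators $[a_i,b_{ji}]$ and $[b_{1i},\varphi_{1i}]$ and the action of $\mu_{2^n}$ on $\mathcal W$, we see that it maps onto $\Lie D$. Hence $\ker\rho\cap[P,P]$ has dimension at least $\dim Z$.

But $\Lie\ker\rho=\Lie Z$. So $\ker\rho$ is smooth, its identity component $Z'$ lies in the affine group $[P,P]$, and $P$ is affine. Moreover $\rho(P)$ contains $D$. It is therefore the product of $\GG_m\ltimes\mathcal W$ and the preimage in $H_0$ of an algebraic subgroup $A'\subset A$. Let $P_0$ be the identity component of $\rho^{-1}(H_0)$.

\emph{Step 2: $Z'$ is central in $P_0$.} The commutator pairing $\mathcal W[n]\times\mathcal W[n]\to Z[n]$ is $P$-equivariant, and it is invariant under the action of $H$ on $\mathcal W$. So $P$ acts trivially on $\Lie Z$. Let $\lambda$ be a cocharacter of $P$ lifting a positive multiple of the given cocharacter of $H$. It acts trivially on $\Lie P_0$, so it centralizes $P_0$.

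Let $P_+$ and $P_-$ be the subgroups contracted by $\lambda$ and $\lambda^{-1}$ \cite[2.1]{CGP}. They meet $\ker\rho$ trivially, and they map isomorphically to the two factors of $\mathcal W$. The group $P_0$ normalizes them, and it centralizes them because $H_0$ centralizes $\mathcal W$. So $P_0$ centralizes $[P_+,P_-]$. This is a connected subgroup of $\ker\rho$ whose Lie algebra contains $\Lie Z$, so it equals $Z'$.

\emph{Step 3: the commutator pairing.} By Step 2, the commutator in $\wh P_0$ induces a biadditive map $B\colon\wh D_0\times\wh A'\to\wh Z'$ which satisfies the Jacobi identity. Keep only the coordinate indexed by $00$ or $0$ in each block $W_j^{d_j}$. This gives a projection
\[
 A'\to\{(a_i,b_i,\varphi_{1i})_i\}\times\prod\nolimits_jW_j,
\]
which is an \'etale isogeny, as one sees on Lie algebras. Its formal inverse gives homomorphisms $a_i$, $b_{ji}$, $\varphi_{1i}\colon\wh\GG_a\to\wh A'$. Their components in $W_j^{d_j}$ are killed by $2$. Since $j\geq2$, these have zero initial Witt component, so they do not affect commutators in $H_0$.

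For $g\in\wh A'$ with vanishing coordinates $a$ and $b$, the Jacobi identity therefore reads
\[
 B\bigl(c_{ji}(xy),g\bigr)=B\bigl(e_i(y\,\varphi_{ji}(g)),a_i(x)\bigr).
\]
Take $j=1$ and let $g$ run through the curve $\varphi_{1i}$. Comparing monomials shows that $B(e_i(y),a_i(x))=h'_i(xy)$ for a homomorphism $h'_i\colon\wh\GG_a\to\wh Z'$. Hence, for all $j$ and all $g$ as above,
\[\tag{$\ddagger$}
 B\bigl(c_{ji}(x),g\bigr)=h'_i\bigl(x\,\varphi_{ji}(g)\bigr).
\]
The map $h'=\sum_i h'_i\colon\wh M\to\wh Z'$ has the same differential as $V^{n-1}h$. So its kernel has dimension at most $2$.

\emph{Step 4: the power relations.} Let $A_j\subset A'$ be the identity component of the preimage of the factor $W_j$, and let $g$ be the universal point of $\wh A_j$. Lift $g$ to $x\in\wh\Xi$. Then $2^jx=(V^l\tau_l)_l$, where $\tau_l=0$ for $l<j$ and $\tau_j=F^j\bar x_j$. Also $\bar x_l=0$ for $l>j$. A lift of $g$ to $\wh P_0$ commutes with its own $2^j$th power, which lies over $c(\tau)$. So $B(c(\tau),g)=0$. In $(\ddagger)$ only the block $l=j$ contributes, and we get
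\[
 h'(\ell_jF^{j+1}\bar x_j)=0.
\]

Let $L_j\subset\GG_a^{d_j}$ be the image of $A_j$ under $F^{j+1}\bar x_j$. This is a $1$-dimensional algebraic subgroup. Its Lie algebra is spanned by the $\FF_2$-rational vector $u_j\bmod F$. By \ref{gen}, $h'$ kills the completion of $\sum_j\ell_j(L_j)$, so this sum has dimension at most $2$. It therefore equals $L_2\times L_3$. For $j\geq4$ it follows that $L_j=L_2$, and that the map $Q\to Q'$ with graph $\ell_j$ sends $L_2$ into $L_3$.

Parametrize $L_2\simeq\GG_a$ by a vector over $k[F]$. Its $00$-entry $q$ has nonzero constant term. Multiplying on the right by $q^{-1}$ gives a vector $v$ to which $(**)$ applies. We obtain a solution $X'$ of $\Sigma$ in $\FF_2[[F]]$ with $X'_\alpha q\in k[F]$. Write the coefficients of $q$ on the right and expand them in an $\FF_2$-basis of $k$. This shows that $X'_\alpha\in\FF_2(F)$.
\end{proof}

\subsection{Undecidability}

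\begin{thm}\label{two}
Let $p=2$.
\begin{enumerate}
\item There is a solvable formal Lie group $G$ over $k$ with $X(G)=0$ which is not a limit of algebraic groups.
\item No algorithm decides, given $r$ and an infinitesimal group scheme over $\ol\FF_2$, whether the latter is the $r$th Frobenius kernel of an algebraic group. The same holds for affine algebraic groups. Both statements remain true for inputs known to be Frobenius kernels of formal Lie groups.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The equation $Y^2+Y=t$ has a solution $Y_0$ in $\FF_2[[t]]$ and none in $\FF_2(t)$. The group $G=G_{Y_0}^\flat$ is an extension of a formal torus by a solvable group of finite exponent, so $X(G)=0$. By \ref{pin} and \ref{extract}, $G[n]$ is not the $n$th Frobenius kernel of any algebraic group.

(2) Hilbert's tenth problem over $\FF_2(t)$ is undecidable, by Videla \cite{Vi}. The nonzero elements of a Noetherian domain that is not Henselian local form a positive-existential set, by Moret-Bailly \cite{MB}. So the problem is undecidable over $\FF_2[t]_{(t)}$ as well.

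Given equations $q_i(X)=0$ over $\FF_2[t]$, consider the equations
\[
 (Y^2+Y+t)\,q_i(X)=0.
\]
Introduce variables for products to obtain a system $\Sigma$ of degree at most $2$, with its integer $n$. For each of the finitely many tuples $a$ of polynomials of degree less than $n$, the pair $(a,Y_0)$ gives a solution of $\Sigma$ in $\FF_2[[t]]$. The group scheme $G_{(a,Y_0)}^\flat[n]$ is computable, since the algebra $\mathcal A$ of \ref{pin} can be found by search over $\ol\FF_2$.

If one of these group schemes is the $n$th Frobenius kernel of an algebraic group, then by \ref{pin} and \ref{extract} the system $\Sigma$ has a solution in $\FF_2[t]_{(t)}$. Hence so do the equations $q_i=0$. Conversely, let $X$ be a solution of the latter in $\FF_2[t]_{(t)}$. Choose $a\equiv X$ and a polynomial $Y_1\equiv Y_0$ modulo $t^n$. By \ref{rational}, $G_{(a,Y_0)}^\flat[n]=G_{(X,Y_1)}^\flat[n]$ is the $n$th Frobenius kernel of an affine algebraic group. So an algorithm as in (2) would solve Hilbert's tenth problem over $\FF_2[t]_{(t)}$.
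\end{proof}

\end{document}
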